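\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cD{{\mathcal D}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cL{{\mathcal L}}
\newcommand\cY{{\mathcal Y}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fk{{\mathfrak k}}
\newcommand\ep{\epsilon}
\newcommand\dbar{\overline\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{On the limit of twisted extremal metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Calabi's problem asks for an extremal metric in a given K\"ahler class, and in particular for a metric of constant scalar curvature (cscK). X.~Chen \cite{Ch1} proposed to reach such metrics along a path of twisted equations. Let $(M,J,\omega)$ be a compact connected K\"ahler manifold of dimension $n$. Write $R_\varphi$ for the scalar curvature of $\omega_\varphi=\omega+\sqrt{-1}\partial\dbar\varphi$ and $\underline R$ for its average. The path is
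\begin{equation}\label{csck}
R_{\varphi_t}-\underline R=(1-t)(\tr_{\varphi_t}\omega-n).
\end{equation}

Chen, P\u aun and Zeng \cite{CPZ} proved that if $[\omega]$ contains a cscK metric, then \eqref{csck} has solutions for $t$ near $1$, which converge smoothly to a cscK metric. They conjectured that solutions still exist when $M$ only degenerates to a cscK manifold. The metrics then need not converge on $M$, and one would like to know whether the path finds the degenerate manifold. We show that it does, we determine the rate, and we show that the convergence is never smooth if $[\omega]$ has no extremal metric.

\medskip
\noindent Following Chen--Sun \cite{CS}, a K\"ahler manifold $(M_0,J_0,\omega_0)$ is \emph{adjacent} to $[\omega]$ if there are K\"ahler forms $\omega_i\in[\omega]$ and diffeomorphisms $f_i:M_0\to M$ such that $f_i^*J\to J_0$ and $f_i^*\omega_i\to\omega_0$ in $C^\infty$. This covers the case $M_0=M$ of \cite{CPZ}, as well as smooth central fibers of test configurations. The class $[\omega]$ need not be rational.

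\begin{thm}\label{thm1}
Suppose that a cscK manifold $(M_0,J_0,\omega_0)$ is adjacent to $[\omega]$. Then \eqref{csck} has a unique solution $\omega_{\varphi_t}$ for each $t<1$ close to $1$. There are $\gamma\in(0,1)$ and diffeomorphisms $f_t:M_0\to M$ with the following properties.
\begin{enumerate}
\item[{\rm(1)}] For every $k$,
\[
\|f_t^*J-J_0\|_{C^k}+\|f_t^*\omega_{\varphi_t}-\omega_0\|_{C^\gamma}\le C_k\sqrt{1-t}.
\]
\item[{\rm(2)}] Every sequence $t_j\to1$ has a subsequence along which $f_t^*\omega_{\varphi_t}\to\omega_0$ in $C^\infty_{\rm loc}$ outside a proper analytic subset of $M_0$.
\end{enumerate}
\end{thm}

For extremal metrics, let a compact torus $T$ act by Hamiltonian isometries on $(M,\omega)$ and on $(M_0,\omega_0)$. We say that $M_0$ is \emph{$T$-adjacent} to $[\omega]$ if the $\omega_i$ above are invariant and the $f_i$ are equivariant. Given $\zeta\in{\rm Lie}(T)$ and an invariant $\varphi$, let $\rho_\varphi$ be the function with average $\underline R$ such that $i_\zeta\omega_\varphi=-d\rho_\varphi$.

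\begin{thm}\label{thm2}
Suppose that $(M_0,J_0,\omega_0)$ is extremal and $T$-adjacent to $[\omega]$, and that its extremal field $\zeta=J_0\nabla R_{\omega_0}$ belongs to ${\rm Lie}(T)$. Then the conclusions of Theorem \ref{thm1} hold, with equivariant $f_t$, for the $T$-invariant solutions of
\begin{equation}\label{ext}
R_{\varphi_t}-\rho_{\varphi_t}=(1-t)(\tr_{\varphi_t}\omega-n).
\end{equation}
\end{thm}

Some invariance of $\omega$ is necessary. If $t<1$ and $R_\varphi-(1-t)\tr_\varphi\omega$ is the Hamiltonian of a Killing field $\xi$ of $\omega_\varphi$, then $0=\xi(\tr_\varphi\omega)=-\Delta_\varphi(\xi\varphi)$, and so $\cL_\xi\omega=0$. This hypothesis is used in the proof of \cite[Theorem 1.2]{CPZ}, although it is missing from the statement.

In \cite{CPZ} the deformation theorem is used to prove uniqueness of extremal metrics. In the same way we obtain uniqueness of extremal degenerations, which Chen--Sun \cite{CS} proved for cscK metrics in integral classes.

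\begin{cor}\label{cor}
For $j=1,2$, let $M_j$ be an extremal manifold which is $T_j$-adjacent to $[\omega]$, with extremal field in ${\rm Lie}(T_j)$. Then $M_1$ and $M_2$ are holomorphically isometric.
\end{cor}

\noindent One might expect the convergence in Theorem \ref{thm1} to be smooth, as it is in \cite{CPZ}. This is false. In the next statement $\iota$ is the functional of \cite{CPZ}, recalled in Section 2.

\begin{thm}\label{thm3}
In the setting of Theorem \ref{thm2}, assume that $[\omega]$ contains no extremal metric.
\begin{enumerate}
\item[{\rm(1)}] We have $\iota(\varphi_t)=(\nu+o(1))\log\frac1{1-t}$, where $\nu>0$ is given by \eqref{nu}.
\item[{\rm(2)}] The rate is optimal: if $f_t$ are any diffeomorphisms such that $f_t^*\omega_{\varphi_t}\to\omega_0$ uniformly, then $\liminf_{t\to1}(1-t)^{-1/2}\|f_t^*J-J_0\|_{C^1}>0$.
\item[{\rm(3)}] We have $\liminf_{t\to1}\sup_M|R_{\varphi_t}-\rho_{\varphi_t}|>0$. In particular, $C^\gamma$ can never be replaced by $C^2$ in Theorems \ref{thm1} and \ref{thm2}.
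\end{enumerate}
\end{thm}

Moreover, no H\"older exponent works for all manifolds.

\begin{thm}\label{thm4}
Let $E_r$ be Atiyah's indecomposable unipotent bundle of rank $r\ge4$ on an elliptic curve $\Gamma$. The cscK product $\Gamma\times\bP^{r-1}$ is adjacent to a K\"ahler class on $M=\bP(E_r)$. For every $\omega$ in this class, $\sup_MR_{\varphi_t}\ge c(1-t)^{2-r}$, and Theorem \ref{thm1}{\rm(1)} fails for every choice of $f_t$ if $\gamma>2/(r-1)$.
\end{thm}

\noindent The new content of these results is the behavior as $t\to1$. For polarized manifolds, the existence statement in Theorem \ref{thm1} already follows from the theorem of Chen--Cheng \cite{CC} and the lower bounds for the K-energy of Chen \cite{Ch2} and Tosatti \cite{To}; see He \cite{He} for the extremal version of \cite{CC}. In the anticanonical class of a K-semistable Fano manifold, Gromov--Hausdorff convergence to the polystable degeneration is known, even when the latter is singular \cite{DS,Li,LWX}. That theory rests on a lower bound for the Ricci curvature, which \eqref{csck} does not provide in a general class. For geometric flows near a smooth degeneration, see Chen--Sun \cite{CS} and Lam \cite{La}. We do not treat singular or noncompact limits; Tian--Zhang \cite{TZ} describe what can happen on a general K-semistable manifold.

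Our proof selects the solution by minimizing over an orbit, as in Bando--Mabuchi \cite{BM} and \cite{CPZ}, but the orbit now lies in the Kuranishi slice of $M_0$, as in \cite{Sz,CS}. The difficulty is that the term $(1-t)\omega$, seen from $M_0$, is not uniformly small and may blow up. Its \emph{potential}, however, is small in some $C^\gamma$. We therefore write the equation as a second order system and absorb this potential into the volume form, a device taken from \cite{CC}.

\medskip
Section 2 sets up the slice and the system. Section 3 proves Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor}. Section 4 proves Theorems \ref{thm3} and \ref{thm4}.

\section{Preliminaries}

Theorem \ref{thm1} is the case of Theorem \ref{thm2} in which $T$ is trivial, so we work with the latter. Unless stated otherwise, functions and tensors are $T$-invariant. Integrals are divided by the total volume. We put $\ep=1-t$, $S=R-\rho$ and $d^cu=-\frac12du\circ J$, so that $dd^c=\sqrt{-1}\partial\dbar$.

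The Monge--Amp\`ere energy $E$ and the modified K-energy $\cE$ vanish at $\varphi=0$ and satisfy $dE=\int\dot\varphi\,\omega_\varphi^n$ and $d\cE=-\int\dot\varphi\,S\,\omega_\varphi^n$. We set $\iota(\varphi)=E(\varphi)-\int\varphi\,\omega_\varphi^n$. Then
\begin{equation}\label{lip}
d\iota(\dot\varphi)=\int\dot\varphi\,(\tr_\varphi\omega-n)\,\omega_\varphi^n,\qquad |d\iota(\dot\varphi)|\le2n\sup|\dot\varphi|.
\end{equation}
The solutions of \eqref{ext} are the critical points of $\cE+\ep\iota$. This functional is strictly convex along weak geodesics, which gives the following result.

\begin{thm}[\cite{BB,CLP}, {\cite[\S4]{CPZ}}]\label{uniq}
For $t<1$, at most one $T$-invariant metric in $[\omega]$ solves \eqref{ext}.
\end{thm}

\noindent On $(M_0,J_0,\omega_0)$ let $L=\dbar\nabla^{1,0}$ and $\cD=L^*L$. Since $\zeta\in{\rm Lie}(T)$, the operator $\cD$ is real on invariant functions, and $-\cD$ is the linearization of $S$. Let $\fh$ be its kernel on real invariant functions. For a function $a$, define $X_a$ by $i_{X_a}\omega_0=\frac12da$. The fields $X_a$ with $a\in\fh$ form the Lie algebra $\fk$ of a compact connected group $K$ of holomorphic isometries commuting with $T$. For $\xi\in\fk$ we write $\xi=X_{h_\xi}$ with $\int h_\xi\,\omega_0^n=0$. Let $G=K^{\bC}$, with Lie algebra $\fg$.

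Let $\cJ$ be the space of invariant almost complex structures compatible with $\omega_0$. The Beltrami form $\mu$ of $J'\in\cJ$ is the $J_0$-antilinear endomorphism such that $(1+\mu)J'=J_0(1+\mu)$. It is a holomorphic coordinate on $\cJ$. Let $V$ be the finite dimensional $K$-module of those $\mu\in\Omega^{0,1}(T^{1,0})$ which are tangent to $\cJ$ and satisfy $\dbar\mu=0$ and $L^*\mu=0$. We use Kuranishi's theorem in the following form. See \cite[Lemma 6.1]{CS} and the map $\Phi_1$ in the proof of \cite[Proposition 7]{Sz}, and \cite[\S2]{RT} for the invariant setting.

\begin{thm}\label{slice}
There are a ball $B\subset V$ and a $K$-equivariant holomorphic embedding $\Phi:B\to\cJ$, $v\mapsto J_v$, smooth on $B\times M_0$, with Beltrami form $\mu(v)=v+O(|v|^2)$, such that the following holds. If $J_i'\in\cJ$ are integrable and tend to $J_0$ in $C^\infty$, then for large $i$ there are equivariant diffeomorphisms, isotopic to the identity, taking $J'_i$ to $J_{v_i}$, where $v_i\to0$.
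\end{thm}

Let $Z\subset B$ be the analytic set of those $v$ for which $J_v$ is integrable. Equivariance and holomorphicity give
\begin{equation}\label{inf}
D\Phi_v\big((\xi+i\eta)v\big)=-\cL_{\xi+J_v\eta}J_v\qquad(v\in Z,\ \xi,\eta\in\fk).
\end{equation}
Write $V=V^G\oplus V'$, where $V'$ is the sum of the nontrivial irreducible submodules.

\begin{lem}\label{trans}
After shrinking $B$, the following hold for $v\in Z$.
\begin{enumerate}
\item[{\rm(1)}] The stabilizer $\fg_v$ has the same dimension as the space of invariant holomorphic vector fields with zeros on $(M_0,J_v)$.
\item[{\rm(2)}] If $v\in V^G$, $y\in V'$ and $D\Phi_v(y)=\cL_XJ_v$ for some vector field $X$, then $y=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For real $a,b\perp\fh$ and $y\in V$ we have
\[
\|a\|_{W^{2,2}}+\|b\|_{W^{2,2}}+|y|\le C\|\cL_{X_a+J_vX_b}J_v-D\Phi_v(y)\|_{L^2}.
\]
Indeed, at $v=0$ the first term on the right is a multiple of $L(a+ib)$, which is orthogonal to $V$, and the estimate persists for small $v$. Using \eqref{inf} to remove the components in $\fh$, we deduce that for arbitrary $a,b$,
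\begin{equation}\label{tr}
\cL_{X_a+J_vX_b}J_v=D\Phi_v(y)\quad\Longrightarrow\quad a,b\in\fh\ \text{ and }\ y\in\fg v.
\end{equation}
The holomorphic fields with zeros are the holomorphic fields of the form $X_a+J_vX_b$ \cite{LS}. So (1) follows from \eqref{inf} and \eqref{tr}.

In (2) we may average $X$ over $T$. Since $\cL_XJ_v$ is tangent to $\cJ$, the $(0,1)$-form dual to $X^{1,0}$ is $\dbar$-closed. Hence $X=X_a+J_vX_b+X'$, with $X'$ dual to a harmonic form. The connected group $K$ acts by isometries of $(\omega_0,J_v)$, so it fixes $X'$. For $k\in K$, \eqref{tr} now gives $ky-y\in\fg v=0$. Thus $y\in V^G\cap V'=0$.
\end{proof}

Let $\Ric_v$ be the Chern--Ricci form of $(\omega_0,J_v)$, let $R(J_v)$ be its trace, and put $\rho_0=R(J_0)$.

\begin{lem}\label{moment}
We have $R(J_v)-\rho_0=O(|v|^2)$. There are a $K$-invariant Hermitian norm on $V$ and a smooth $K$-invariant function $\kappa(v)=|v|^2+O(|v|^3)$ on $B$ such that
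\begin{equation}\label{kappa}
d\kappa_v(i\xi v)=-\int h_\xi\,(R(J_v)-\rho_0)\,\omega_0^n\qquad(\xi\in\fk).
\end{equation}
\end{lem}

\begin{proof}
By Donaldson and Fujiki \cite{Do,Fu}, $R-\rho_0$ is a moment map for the action on the K\"ahler manifold $\cJ$ of the Hamiltonian diffeomorphisms commuting with $T$. Its derivative at $J_0$ vanishes on $V$, since $V$ is orthogonal to the image of $L$. Take a $K$-invariant potential $\kappa$ for the pullback of the K\"ahler form to $B$, and remove its pluriharmonic Taylor terms of degree at most two. Up to constant factors, both sides of \eqref{kappa} are Hamiltonians for $\xi$ which vanish at $0$. They therefore agree once $\kappa$ is multiplied by a universal constant. This constant is positive; its sign is the one expressing the convexity of the K-energy along smooth geodesics.
\end{proof}

We use this norm from now on, and turn to the equation. For $v\in B$ put
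\[
d_v^c\phi=-\tfrac12d\phi\circ J_v,\qquad\omega_{v,\phi}=\omega_0+dd^c_v\phi,\qquad\rho_{v,\phi}=\rho_0+d^c_v\phi(\zeta).
\]
Consider the following system, with parameters $(v,u,\ep)$ and unknowns $\phi\perp\fh$, $F$ and $h\in\fh$:
\begin{equation}\label{sys}
\begin{aligned}
\omega_{v,\phi}^n&=e^{F-u}\omega_0^n,\\
n(\Ric_v-\ep\omega_0-dd^c_vF)\wedge\omega_{v,\phi}^{n-1}-(\rho_{v,\phi}-n\ep)\,\omega_{v,\phi}^n&=h\,\omega_0^n.
\end{aligned}
\end{equation}
No derivative of $u$ appears. If $v\in Z$, $\chi=\omega_0+dd^c_v\psi$ and $u=\ep\psi$, then eliminating $F$ turns \eqref{sys} into
\begin{equation}\label{sys2}
\big(S(\omega_{v,\phi})-\ep(\tr_{\omega_{v,\phi}}\chi-n)\big)\,\omega_{v,\phi}^n=h\,\omega_0^n.
\end{equation}
In this case $h$ has mean zero.

\begin{prop}\label{ift}
There is $\delta>0$ such that for $|v|\le2\delta$ and $(u,\ep)=0$ the system \eqref{sys} has a solution $(\phi_v,F_v,h_v)=O(|v|^2)$ which is $K$-equivariant and jointly smooth. For each $\gamma\in(0,1)$ there is $\delta_\gamma>0$ such that this solution extends to $\|u\|_{C^\gamma}+|\ep|\le\delta_\gamma$, with
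\begin{equation}\label{est}
\|\phi-\phi_v\|_{C^{2,\gamma}}+\|F-F_v\|_{C^{2,\gamma}}+|h-h_v|\le C_\gamma(\|u\|_{C^\gamma}+|\ep|).
\end{equation}
Smooth families of smooth parameters give smooth families of smooth solutions.
\end{prop}

\begin{proof}
The system defines a smooth map of $u\in C^\gamma$, $\phi,F\in C^{2,\gamma}$ and $(v,\ep,h)$, with values in $C^\gamma\times C^\gamma$. Its linearization in the unknowns at the origin is
\[
(\phi,F,h)\mapsto(\Delta\phi-F,\ -\Delta F+P\phi-h),
\]
where $P$ has order two and $-\Delta^2+P=-\cD$. The principal part is triangular and elliptic, and the unknown $h$ compensates for the constraint $\phi\perp\fh$. So the index is zero. An element of the kernel satisfies $-\cD\phi=h$, and hence vanishes.

The implicit function theorem with exponent $1/2$ now gives $(\phi_v,F_v,h_v)$. It is equivariant by uniqueness, and it is $O(|v|^2)$ by Lemma \ref{moment}. Applying Schauder estimates to the two equations in turn shows that solutions are smooth when $u$ is smooth. At a smooth solution the kernel and the index of the linearization do not depend on the H\"older space. In particular the linearization at $(\phi_v,F_v,h_v)$ is invertible for every $\gamma$, with $\delta$ independent of $\gamma$. A second application of the implicit function theorem, uniform on the compact ball $|v|\le2\delta$, gives \eqref{est}. Applying it in $C^{k,\gamma}$ gives the last assertion.
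\end{proof}

Put $\sigma_v=\omega_{v,\phi_v}$, and define
\[
\cE_v(\phi)=\int\log\frac{\omega_{v,\phi}^n}{\omega_0^n}\,\omega_{v,\phi}^n-\int_0^1\!\!\int\phi\,\big(n\Ric_v\wedge\omega_{v,s\phi}^{n-1}-\rho_{v,s\phi}\,\omega_{v,s\phi}^n\big)\,ds.
\]
This is a smooth function of $v$ and of small $\phi\in C^{2,\gamma}$. For $v\in Z$ it is the modified K-energy of $\omega_{v,\phi}$ relative to $\omega_0$. By \eqref{sys2}, $\phi_v$ is then a critical point of $\cE_v$ on $\fh^\perp$, so
\begin{equation}\label{quad}
\cE_v(\phi)=\cE_v(\phi_v)+O(\|\phi-\phi_v\|_{C^{2,\gamma}}^2)\qquad(v\in Z,\ \phi\perp\fh).
\end{equation}
Since $\cE_v(0)=0$ and $d\cE_0(0)=0$, we have $\cE_v(\phi_v)=O(|v|^3)$. Thus
\[
e(v):=\kappa(v)+\cE_v(\phi_v)=|v|^2+O(|v|^3)
\]
is a smooth $K$-invariant function. We fix $\delta$ so small that, for $|v|\le2\delta$, the Hessian of $e$ lies between $\frac12$ and $2$ times that of $|v|^2$, and
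\begin{equation}\label{small}
|d\phi_v(J_v\eta)|\le\tfrac14\|h_\eta\|_{L^2}\qquad(\eta\in\fk).
\end{equation}

\medskip
\noindent Finally we lift an orbit to the space of potentials, following \cite{Sz,CS}. Let $v_0\in Z$ with $|v_0|<\delta/4$, and suppose that $(M,J,[\omega])=(M_0,J_{v_0},[\omega_0])$. Put $\Omega=\{g\in G:|gv_0|<2\delta\}$. For $g=k\exp(i\xi)$, with $k\in K$ and $\xi\in\fk$, set
\[
N(g)=N(\xi)=-\min h_\xi .
\]
Since $h_\xi$ has mean zero, $N(\xi)$ is comparable to $|\xi|$.

\begin{lem}\label{orbit}
There is a smooth family of equivariant biholomorphisms $\tau_g:M\to(M_0,J_{gv_0})$, $g\in\Omega$, with $\tau_{\rm id}={\rm id}$ and $\tau_{kg}=k\circ\tau_g$. Write $\tau_g^*\omega_0=\omega_{\varphi_g}$ with $E(\varphi_g)=0$, and put $\psi_g=-\varphi_g\circ\tau_g^{-1}$, so that $\tau_{g*}\omega=\omega_0+dd^c_{gv_0}\psi_g$. Along a path $g(s)=\exp(is\eta)g$ in $\Omega$ we have
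\begin{equation}\label{flow}
\dot\tau=(J_{g(s)v_0}\eta)\circ\tau,\qquad\dot\varphi=h_\eta\circ\tau.
\end{equation}
Moreover, there are constants $c_0$ and $C$ such that for all $g\in\Omega$ and $\gamma\in(0,1)$,
\begin{equation}\label{three}
\cE(\varphi_g)=c_0+\kappa(gv_0),\quad|\iota(\varphi_g)-N(g)|\le C,\quad\|\psi_g\|_{C^\gamma}\le C(1+N(g))e^{C\gamma N(g)}.
\end{equation}
\end{lem}

\begin{proof}
The function $s\mapsto|\exp(is\xi)v_0|^2$ is convex, so $\Omega$ retracts onto $K$. The integrability condition for $J_{gv_0}$ is holomorphic in $g$ and holds on $K$, hence on $\Omega$. Thus $\Omega\times M_0$, with the structure $J_{gv_0}$ on the fiber over $g$, is a complex manifold. The group $K$ acts holomorphically on it by $(g,x)\mapsto(kg,kx)$. The complexified infinitesimal action is a flat holomorphic connection over $\Omega$. Its holonomy is trivial, because over $K$ parallel transport is the action of $K$. Let $\tau_g$ be parallel transport from the identity. This gives the first formula in \eqref{flow}. The second follows from $\cL_{J_v\eta}\omega_0=dd^c_vh_\eta$ and $\int h_\eta\,\omega_0^n=0$.

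The formula for $\cE$ follows from \eqref{flow} and \eqref{kappa}. For the other two assertions we may take $g=\exp(i\xi)$. Then
\[
\varphi_g=\varphi_{\rm id}+\int_0^1h_\xi\circ\tau_{\exp(is\xi)}\,ds.
\]
A minimum point of $h_\xi$ is a zero of $\xi$, so it is fixed by the flow. Hence $\inf\varphi_g=-N(\xi)+O(1)$. The metrics $(\omega_0,J_v)$ with $|v|\le2\delta$ have uniformly controlled Green functions, and $\Delta_{\varphi_g}\varphi_g\le n$. Therefore
\[
\iota(\varphi_g)=-\int\varphi_g\,\omega_{\varphi_g}^n=-\inf\varphi_g+O(1)=N(\xi)+O(1).
\]
The formula for $\varphi_g$ also gives $\|\psi_g\|_{C^0}\le C(1+|\xi|)$ and, by Gronwall's lemma, $\|\psi_g\|_{C^1}\le Ce^{C|\xi|}$. The H\"older bound follows by interpolation.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We first solve the equation on any small deformation of $M_0$. We keep the notation of Lemma \ref{orbit}. Constants may depend on $v_0$ and $\omega$, but not on $\ep$.

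\begin{prop}\label{main}
There are $\gamma\in(0,1)$ and $A,C>0$ such that for every small $\ep>0$ there are $g_\ep\in\Omega$ and a smooth function $\phi^\ep$ with the following properties, where $v_\ep=g_\ep v_0$.
\begin{enumerate}
\item[{\rm(1)}] The metric $\tau_{g_\ep}^*\omega_{v_\ep,\phi^\ep}$ solves \eqref{ext}, and $\|\phi^\ep-\phi_{v_\ep}\|_{C^{2,\gamma}}\le C\ep^{2/3}$.
\item[{\rm(2)}] We have $|v_\ep|<\delta$ and $N(g_\ep)\le A\log(1/\ep)$. Whenever $|gv_0|\le\delta$,
\[
e(v_\ep)+\ep N(g_\ep)\le e(gv_0)+\ep N(g)+C\ep.
\]
\item[{\rm(3)}] Every limit point $w$ of $v_\ep$ as $\ep\to0$ satisfies $|w|\le2|v_0|$, and $(J_w,\sigma_w)$ is extremal with field $\zeta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cY=\overline{Gv_0}\cap\{|v|\le\delta\}\subset Z$, and let $e_*$ be the minimum of $e$ on $\cY$. Since $\frac12|v|^2\le e(v)\le2|v|^2$, every minimum point $w_*$ satisfies $|w_*|\le2|v_0|<\delta/2$. Fix one. Embed $G$ algebraically in some $SL_m(\bC)$, with $K\subset SU(m)$. The function
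\[
s\mapsto\min\{\|g\|:|gv_0-w_*|\le s\}
\]
is semialgebraic, so it is bounded by a power of $1/s$ as $s\to0$. Hence there are $A_0$ and $g'_\ep\in G$ with
\begin{equation}\label{test}
e(g'_\ep v_0)\le e_*+C\ep,\qquad N(g_\ep')\le A_0\log(1/\ep),\qquad|g'_\ep v_0|<\delta.
\end{equation}

Put $A=A_0+1$, and consider the compact set
\[
D_\ep=\{g\in G:|gv_0|\le\delta,\ N(g)\le A\log(1/\ep)\}.
\]
By \eqref{three} we can choose $\gamma$ so that $\|\ep\psi_g\|_{C^\gamma}\le\ep^{2/3}$ on $D_\ep$ for all small $\ep$. For $g\in D_\ep$ let $(\phi,F,h)$ be the solution of \eqref{sys} with parameters $(gv_0,\ep\psi_g,\ep)$, and define
\[
\cF(g)=(\cE+\ep\iota)(\varphi_g+\phi\circ\tau_g).
\]
By \eqref{est}, \eqref{quad} and \eqref{three}, the first term is $c_0+e(gv_0)+O(\ep^{4/3})$. By \eqref{lip} and \eqref{three}, the second is $\ep N(g)+O(\ep)$. Thus, uniformly on $D_\ep$,
\begin{equation}\label{red}
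\cF(g)=c_0+e(gv_0)+\ep N(g)+O(\ep).
\end{equation}

Let $g_\ep$ minimize $\cF$ on $D_\ep$, and let $\phi^\ep$ be the corresponding $\phi$. Comparison with \eqref{test} gives
\begin{equation}\label{cmp}
e(v_\ep)+\ep N(g_\ep)\le e_*+A_0\,\ep\log(1/\ep)+C\ep.
\end{equation}
Since $e(v_\ep)\ge e_*$ and $N\ge0$, it follows that $e(v_\ep)\to e_*$ and $N(g_\ep)\le A_0\log(1/\ep)+C$. So $g_\ep$ is an interior point of $D_\ep$ when $\ep$ is small. The inequality in (2) follows from \eqref{red} if $g\in D_\ep$, and from \eqref{cmp} otherwise.

It remains to show that $h=0$ at $g_\ep$. Write $h=h_\eta$ with $\eta\in\fk$, and differentiate $\cF$ along $\exp(is\eta)g_\ep$ at $s=0$. By \eqref{flow} and \eqref{sys2},
\[
0=-\int\big(h+d\phi^\ep(J_{v_\ep}\eta)+\dot\phi\big)\,h\,\omega_0^n.
\]
The term with $\dot\phi$ vanishes, because $\dot\phi\perp\fh$; no estimate for $\dot\phi$ is needed. By \eqref{small} and \eqref{est}, we have $|d\phi^\ep(J_{v_\ep}\eta)|\le\frac12\|h\|_{L^2}$ for small $\ep$. Hence $h=0$, which proves (1).

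A limit point $w$ minimizes $e$ on $\cY$, so $|w|\le2|v_0|$. By \eqref{est} we have $h_w=0$, that is, $S(\sigma_w)=0$. This proves (3).
\end{proof}

Part (3) recovers the known fact \cite{Sz,RT} that a small deformation $J_{v_0}$ has an adjacent extremal manifold, namely $(M_0,J_w,\sigma_w)$. Theorem \ref{thm2} therefore applies to all such deformations.

We will compare limits by means of the following observation.

\begin{lem}\label{lim}
Let $H_j$ be holomorphic isometries between two sequences of K\"ahler structures on fixed compact manifolds. Suppose that each sequence converges to a smooth K\"ahler structure, the complex structures in $C^\infty$ and the forms uniformly. Then a subsequence of $H_j$ converges in $C^\infty$ to a holomorphic isometry between the limits.
\end{lem}

\begin{proof}
The maps $H_j^{\pm1}$ are uniformly Lipschitz. Elliptic estimates for the Cauchy--Riemann equations then bound them in every $C^k$.
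\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
\emph{Step 1: passing to the slice.} Let $f_i$ and $\omega_i$ be as in the definition of adjacency. By the Hodge--Riemann relations, the $L^2(\omega_i)$ norm of the harmonic representative of a class in $H^2(M,{\mathbb R})$ does not depend on $i$. So the maps $f_i^*$ on $H^2$ are uniformly bounded. They preserve the integral lattices, so they are constant along a subsequence, and then $f_i^*[\omega]=[\omega_0]$. By Moser's argument we may assume that $f_i^*\omega_i=\omega_0$. Theorem \ref{slice} now gives points $v_i\to0$ in $Z$ and equivariant isomorphisms $(M,J,[\omega])\simeq(M_0,J_{v_i},[\omega_0])$.

\smallskip
\emph{Step 2: identifying the limit.} Apply Proposition \ref{main} to each $v_i$ with $i$ large. This proves existence, and by Theorem \ref{uniq} all these constructions give the same metrics $\omega_{\varphi_t}$ on $M$. Choose a sequence $\ep\to0$ along which, for every $i$, the points $v_\ep$ associated with $v_i$ converge to some $w_i$. By Lemma \ref{lim} the structures $(J_{w_i},\sigma_{w_i})$ are all equivariantly isomorphic. Since $|w_i|\le2|v_i|\to0$, they converge smoothly to $(J_0,\omega_0)$. By Lemma \ref{lim} again, they are isomorphic to it.

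Fix one $i$, and write $v_0=v_i$ and $w=w_i$. We have obtained an equivariant holomorphic isometry $H:(M_0,J_0,\omega_0)\to(M_0,J_w,\sigma_w)$. Lemma \ref{trans}(1) shows that $\fg_w=\fg$, so $w\in V^G$. The projection to $V^G$ is constant on $\overline{Gv_0}$. Hence
\[
v_0=w+y_0,\qquad v_\ep=w+y_\ep,\qquad y_0\in V',\qquad y_\ep=g_\ep y_0,\qquad0\in\overline{Gy_0}.
\]

\smallskip
\emph{Step 3: the rate.} The linear form $de_w$ is $K$-invariant, so it vanishes on $V'$. By the bound on the Hessian, $\frac12|y|^2\le e(w+y)-e(w)\le2|y|^2$ for $y\in V'$. Proposition \ref{main}(2) becomes
\begin{equation}\label{key}
\tfrac12|y_\ep|^2+\ep N(g_\ep)\le2|gy_0|^2+\ep N(g)+C_1\ep\qquad\text{whenever }|gv_0|\le\delta.
\end{equation}
The null cone $\{y\in V':0\in\overline{Gy}\}$ is closed, being the zero set of the invariant homogeneous polynomials of positive degree. By compactness of its unit sphere, there is a bounded subset of $\fk$ which contains, for each $y$ in this cone, an element $\eta$ with $|\exp(i\eta)y|\le\frac14|y|$. Choose such an $\eta$ for $y_\ep$, and put $g=\exp(i\eta)g_\ep$. By convexity, $|\exp(is\eta)v_\ep|\le|v_\ep|$ for $0\le s\le1$. So \eqref{lip}, \eqref{flow} and \eqref{three} give $N(g)\le N(g_\ep)+C$. Inserting this in \eqref{key}, we obtain
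\begin{equation}\label{rate}
|y_\ep|\le C\sqrt\ep.
\end{equation}
Set $f_t=\tau_{g_\ep}^{-1}\circ H$. Then $f_t^*J=H^*J_{w+y_\ep}$ and $f_t^*\omega_{\varphi_t}=H^*\omega_{w+y_\ep,\phi^\ep}$. Assertion (1) follows from \eqref{rate}, Proposition \ref{main}(1), and the smooth dependence of $J_v$ and $\sigma_v$ on $v$.

\smallskip
\emph{Step 4: smooth convergence outside an analytic set.} The graphs of $\tau_{g_\ep}^{-1}$ are complex submanifolds of $(M_0,J_{v_\ep})\times M$ of fixed volume. Locally the $J_{v_\ep}$ have holomorphic charts converging to charts for $J_w$. By Bishop's theorem \cite{Bi}, a subsequence of the graphs converges in the Hausdorff sense to an $n$-dimensional analytic subset of $(M_0,J_w)\times M$. The points of $M_0$ over which this subset has an infinite fiber form a proper analytic subset $\Sigma$.

Let $x\notin\Sigma$. Along the subsequence, a small connected neighborhood of $x$ is eventually mapped by $\tau_{g_\ep}^{-1}$ into a fixed finite union of disjoint coordinate balls, hence into one of them. Cauchy's estimates bound $\tau_{g_\ep*}\omega$ in every $C^k$ near $x$. The function $u=\ep\psi_{g_\ep}$ is bounded and satisfies $dd^c_{v_\ep}u=\ep(\tau_{g_\ep*}\omega-\omega_0)$, so it too is bounded in every $C^k$ near $x$. Interior Schauder estimates for \eqref{sys} give the same for $\phi^\ep$. This proves (2), with the analytic set $H^{-1}(\Sigma)$.
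\end{proof}

\begin{remark}{\rm
If $M=M_0$ and $\omega_0\in[\omega]$, we can take $v_0=0$. Then $g_\ep$ is bounded by Proposition \ref{main}(2), so $\ep\psi_{g_\ep}$ and $\phi^\ep$ tend to $0$ in $C^\infty$. Moreover \eqref{red} improves to $\cF(g)=c_0+\ep\iota(\varphi_g)+O(\ep^{4/3})$. Hence $\omega_{\varphi_t}$ converges smoothly on $M$ to the unique minimum of $\iota$ on the orbit of $\omega_0$, as in \cite{CPZ}.}
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
The maximal compact tori of the reduced automorphism group of $M$ are conjugate. We may therefore assume that $T_1$ and $T_2$ lie in one such torus $T'$, and choose $\omega$ to be $T'$-invariant. Let $\zeta_1,\zeta_2$ be the two extremal fields, with normalized Hamiltonians $\rho^1,\rho^2$. By Theorem \ref{uniq}, both paths given by Theorem \ref{thm2} are $T'$-invariant.

Put $a=\rho^1-\rho^2$. Neither $\sup|a|$ nor the integrals $\int a(R-\rho^j)\,\omega_\varphi^n$ depend on the $T'$-invariant metric \cite{FM}. Evaluated along the $j$-th path, the $j$-th integral is $O(1-t)$ by \eqref{lip}, so it vanishes. Subtracting, we get $\int a^2\omega_\varphi^n=0$, that is, $\zeta_1=\zeta_2$. The two paths therefore coincide by Theorem \ref{uniq}, and Lemma \ref{lim} identifies their limits.
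\end{proof}

\section{Twisted extremal metrics when the complex structure jumps}

We keep the notation of the proof of Theorem \ref{thm2}. The failure of smooth convergence comes from the following lower bound.

\begin{lem}\label{stretch}
If $V'\ne0$, there is $c>0$ such that $\sup|d\tau_g^{-1}|\ge c\,\|g^{-1}\|_{{\rm End}(V')}$ for all $g\in\Omega$.
\end{lem}

\begin{proof}
We may assume that $g=\exp(i\xi)$. Call $\lambda$ a weight of $\xi$ on a module if $i\lambda$ is an eigenvalue. Then $\|g^{-1}\|=e^{\lambda}$, where $\lambda$ is the largest weight of $\xi$ on $V'$. By Lemma \ref{trans}(2) at $v=0$, the module $V'$ embeds in $H^1(M_0,T^{1,0})$.

We use a consequence of the equivariant holomorphic Morse inequalities of Wu--Zhang \cite[Theorem 2.2]{WZ}. For a Hamiltonian holomorphic circle action on a compact K\"ahler manifold, every weight on the cohomology of an equivariant holomorphic bundle is at most the largest weight on its fibers over the fixed points. Indeed, the factor coming from the normal bundle in those inequalities has only nonpositive weights.

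It follows that $\xi$ has a zero $p$ and a weight $\lambda'\ge\lambda$ on $(T_pM_0,J_0)$. To see this when $\xi$ does not generate a circle, fix a maximal torus of $K$ whose Lie algebra contains $\xi$. For rational elements we may take $p$ to be fixed by the whole torus, since each component of the zero set contains such a point. The inequality then extends by continuity.

Let $\Xi$ be the linearization of $\xi$ at $p$. Put
\[
v(s)=\exp(is\xi)v_0,\qquad U(s)=d\tau_{\exp(is\xi)}(p),\qquad\theta(s)=1+\mu(v(s))_p.
\]
By \eqref{flow}, $\dot U=J_{v(s)}\Xi U$. Since $\mu$ is equivariant and holomorphic, $\dot\theta=J_0(\Xi\theta-\theta\Xi)$. As $\theta J_{v(s)}=J_0\theta$, we get $\frac d{ds}(\theta U)=J_0\Xi\,\theta U$. Therefore
\[
U(1)^{-1}=\theta(0)^{-1}e^{-J_0\Xi}\,\theta(1).
\]
The maps $\theta^{\pm1}$ are uniformly bounded, so $|U(1)^{-1}|\ge ce^{\lambda'}\ge ce^\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
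We have $y_0\ne0$, since otherwise $\sigma_w$ would be an extremal metric in $[\omega]$. Write $g_\ep=k_\ep\exp(i\xi_\ep)$ and $s_\ep=\frac12\log(1/\ep)$.

\smallskip
(1) Call $\xi\in\fk$ admissible if $|\exp(is\xi)y_0|=O(e^{-s})$ as $s\to+\infty$, and set
\begin{equation}\label{nu}
\nu=\tfrac12\inf\{N(\xi):\xi\text{ admissible}\}.
\end{equation}
Small elements of $\fk$ are not admissible, so $\nu>0$. For admissible $\xi$, \eqref{key} with $g=\exp(is_\ep\xi)$ gives $N(g_\ep)\le s_\ep N(\xi)+O(1)$.

Conversely, $\xi_\ep/s_\ep$ is bounded by Proposition \ref{main}(2). The function $s\mapsto\log|\exp(is\xi_\ep/s_\ep)y_0|$ is convex, so by \eqref{rate} it is at most $C-s$ on $[0,s_\ep]$. Every limit point of $\xi_\ep/s_\ep$ is therefore admissible. Hence $\nu$ is finite and $N(g_\ep)/s_\ep\to2\nu$. Finally, $\iota(\varphi_t)=N(g_\ep)+O(1)$.

\smallskip
(2) Apply \eqref{key} with $g=\exp\big(i(1-m/N(g_\ep))\xi_\ep\big)$, where $m=C_1+1$. Then $N(g)=N(g_\ep)-m$ and $|gy_0|\le C|y_\ep|$, so
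\[
|y_\ep|\ge c\sqrt\ep.
\]
Suppose that $f_t^*\omega_{\varphi_t}\to\omega_0$ uniformly and that $\|f_t^*J-J_0\|_{C^1}=o(|y_\ep|)$ along a sequence. The maps $H_\ep=\tau_{g_\ep}\circ f_t$ are uniformly bi-Lipschitz and pull $J_{v_\ep}$ back to $f_t^*J$. By elliptic estimates, a subsequence converges in $C^{1,1/2}$ to a biholomorphism $H_\infty:(M_0,J_0)\to(M_0,J_w)$.

Compose $H_\ep$ on the right with $H_\infty^{-1}$ and with a suitable automorphism of $J_w$ tending to the identity. We obtain maps $x\mapsto\exp_x(X_\ep)$, where $X_\ep\to0$ in $C^{1,1/2}$ and $X_\ep$ is $L^2$-orthogonal to the holomorphic vector fields of $J_w$. These maps pull $J_{w+y_\ep}$ back to $J_w+o(|y_\ep|)$. Expanding, we find that in $C^{1/2}$
\[
\cL_{X_\ep}J_w+D\Phi_w(y_\ep)=o\big(|y_\ep|+\|X_\ep\|_{C^{1,1/2}}\big).
\]
The Schauder estimate gives $\|X_\ep\|_{C^{1,1/2}}\le C|y_\ep|$. Dividing by $|y_\ep|$ and passing to a limit, we obtain $\cL_XJ_w+D\Phi_w(y)=0$ with $y\in V'$ and $|y|=1$. This contradicts Lemma \ref{trans}(2).

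\smallskip
(3) By \eqref{rate}, $\|g_\ep^{-1}\|_{{\rm End}(V')}\ge|y_0|/|y_\ep|\ge c\,\ep^{-1/2}$. The metrics $\omega_{v_\ep,\phi^\ep}$ are uniformly equivalent to $\omega_0$, so Lemma \ref{stretch} gives
\begin{equation}\label{trace}
\sup_M\tr_{\varphi_t}\omega\ge c\sup|d\tau_{g_\ep}^{-1}|^2\ge c'/\ep.
\end{equation}
By \eqref{ext}, $\sup_M(R_{\varphi_t}-\rho_{\varphi_t})\ge c'-n\ep$. On the other hand, convergence to $\omega_0$ in $C^2$ would force $R_{\varphi_t}-\rho_{\varphi_t}\to0$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $Q$ be a nilpotent Jordan block of size $r$. Give the trivial Hermitian bundle $\Gamma\times\bC^r$ the operator $\dbar+sQ\,d\bar z$. For $s\ne0$ these holomorphic bundles are isomorphic, by constant gauge transformations, to $E_r$. On their projectivizations, take the curvature of ${\mathcal O}(1)$ plus a flat form pulled back from $\Gamma$. As $s\to0$ these structures converge to the cscK product $M_0=\Gamma\times\bP^{r-1}$. This proves adjacency.

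Here $T$ is trivial, $G=PGL_r(\bC)$ and $H^1(M_0,T^{1,0})=\bC\oplus\mathfrak{sl}_r$. Thus $V'$ is a submodule of $\mathfrak{sl}_r$. The holomorphic vector fields with zeros on $M$ are the traceless endomorphisms of $E_r$. By Fourier expansion on $\Gamma$, these are the constant traceless matrices commuting with $Q$, and they form a space of dimension $r-1$. By Lemma \ref{trans}(1), the centralizer of $y_0$ in $\mathfrak{sl}_r$ has dimension $r-1$. Since $y_0$ lies in the null cone, it is a regular nilpotent matrix. In particular $V'=\mathfrak{sl}_r$ and $y_0^{r-1}\ne0$.

Now $y_0^{r-1}={\rm Ad}(g_\ep^{-1})(y_\ep^{r-1})$. By \eqref{rate} and Lemma \ref{stretch},
\[
\ell:=\sup|d\tau_{g_\ep}^{-1}|\ge c\,\ep^{-(r-1)/2}.
\]
The first inequality in \eqref{trace} then gives $\sup_MR_{\varphi_t}\ge c\,\ep^{2-r}$ for small $\ep$.

Suppose that Theorem \ref{thm1}(1) holds with an exponent $\beta\in(0,1)$ and some diffeomorphisms $f_t$. As in Lemma \ref{lim}, the maps $\tau_{g_\ep}\circ f_t$ and their inverses are bounded in $C^\infty$. So $\omega_{v_\ep,\phi^\ep}$ is bounded in $C^\beta$. The function $F$ in \eqref{sys} is bounded in $C^2$ by \eqref{est}. The first equation of \eqref{sys} therefore shows that $\ep\psi_{g_\ep}$ is bounded in $C^\beta$.

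Let $x$ be a point where $|d\tau_{g_\ep}^{-1}|=\ell$. Cauchy's estimates at scale $1/\ell$ give $|d\tau_{g_\ep}^{-1}|\ge\ell/2$ on a ball of radius $c/\ell$ about $x$. On this ball,
\[
\Delta\psi_{g_\ep}=\tr_{\omega_0}(\tau_{g_\ep*}\omega)-n\ge c'\ell^2,
\]
where $\Delta$ is the Laplacian of $(\omega_0,J_{v_\ep})$. Comparison with a small multiple of $\ell^2d(x,\cdot)^2$ shows that the oscillation of $\psi_{g_\ep}$ on the ball is bounded below by a positive constant. Hence
\[
\|\ep\psi_{g_\ep}\|_{C^\beta}\ge c\,\ep\,\ell^\beta\ge c'\ep^{1-\beta(r-1)/2},
\]
and so $\beta\le2/(r-1)$.
\end{proof}

\end{document}
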